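\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parrafo}[theorem]{}

\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ca}{ca}
\def\O{{\mathcal{O}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\title{Desingularization as a functor: families, products and flat morphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a field of characteristic zero, the known algorithms of
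desingularization are functorial for smooth morphisms. We construct a
desingularization, by blow-ups with smooth centers, to which every
flat morphism with generically reduced fibers lifts.

A second construction has the same lifting property and commutes with
products. For varieties with isolated singularities over an
algebraically closed field, a third one lifts all flat morphisms.
\end{abstract}

\section*{Introduction.}

Hironaka's theorem \cite{Hir64} gives each variety of characteristic
zero many desingularizations. Much later work asks how naturally one
of them can be chosen. Encinas and Villamayor \cite{EV} derive from
principalization a desingularization to which every group action
lifts. Algorithms are also known to commute with smooth morphisms
(\cite{Wlo}, \cite{Kol}, \cite{BM}), and with all regular morphisms
of quasi-excellent schemes (\cite{Tem12}, \cite{Tem18}).

A smooth morphism only relates points which have the same singularity,
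up to a smooth factor. Koll\'ar \cite[\S4]{Kol} describes two
obstacles to going further. One cannot lift all morphisms, and an
\'etale local desingularization whose exceptional divisor has simple
normal crossings cannot commute with products.

We show that there is nevertheless a much larger category on which
desingularization is a functor. One can choose $R(X)\to X$, once for
each $X$, so that every flat morphism $X\to Y$ with generically reduced
fibers lifts to $R(X)\to R(Y)$. The base and the fibers may be
arbitrarily singular. The centers are still smooth, and the exceptional
divisor has simple normal crossings (Theorem~\ref{ThA}). Without these
last two requirements, the functor can also be made to commute with
products (Theorem~\ref{ThB}).

Lifting one morphism is easy: resolve the target first. The difficulty
is that a single model of $X$ must serve for all targets, and that $X$
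is itself a target. We show that the modifications of $X$ which
targets can impose belong to a finite list, which can be read from the
blow-up sequence of $X$. Dominating this list changes the sequence,
and hence the list, but only in higher codimension.

Ramified morphisms require a different argument, based on a rigidity
property of flat homomorphisms. We carry it out for isolated
singularities (Theorem~\ref{ThC}). We have not been able to treat all
flat morphisms between arbitrary varieties.

Functorial desingularization and principalization are used only
through the statements in \ref{known}. Induction on codimension, and
the extension of a blow-up sequence by taking closures of its centers,
are borrowed from Temkin (\cite{Tem08}, \cite{Tem12}).

\section{Functorial desingularization.}

\begin{parrafo}
A \emph{variety} is a reduced, separated, pure dimensional scheme of
finite type over a field $k$ of characteristic zero. The
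\emph{codimension} of a point $\xi\in X$ is $\dim\O_{X,\xi}$.
A \emph{modification} is a proper morphism, with reduced source, which
is an isomorphism between dense open sets. A \emph{desingularization}
of $X$ is a projective modification, with smooth source, which is an
isomorphism over $\Reg(X)$.

A \emph{base change} of varieties $X'\to X$ will mean either a smooth
morphism or the projection $X_K\to X$ given by a field extension. An
assignment $\rho$ \emph{commutes with base change} if
$\rho(X')=X'\times_X\rho(X)$ in both cases.
\end{parrafo}

\begin{definition}
A morphism of varieties $f:X\to Y$ is a \emph{family} if the open set
on which $f$ is smooth is dense in every fiber.
\end{definition}

Every flat morphism with generically reduced fibers is a family. Since
smooth morphisms are open, families are stable under composition, and
$f^{-1}(\Reg(Y))$ is dense in $X$. So a family has at most one lifting
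to given desingularizations, and liftings respect composition. The
same holds for flat morphisms.

\begin{theorem}\label{ThA}
\textbf{Lifting of families.}
To every variety $X$ one can attach a desingularization $R(X)\to X$ so
that:
\begin{description}
\item[(i)] It is a composition of blow-ups with smooth centers lying
over $\Sing(X)$, and the inverse image of $\Sing(X)$ is a divisor with
simple normal crossings.
\item[(ii)] It commutes with base change.
\item[(iii)] Every family $X\to Y$ lifts to a morphism $R(X)\to R(Y)$.
\end{description}
\end{theorem}

\begin{theorem}\label{ThB}
\textbf{Products.}
To every variety $X$ one can attach a desingularization $M(X)\to X$
which satisfies \textup{(ii)} and \textup{(iii)}, and such that
\[ M(Y\times Z)=M(Y)\times M(Z) \]
as modifications of $Y\times Z$.
\end{theorem}

\begin{theorem}\label{ThC}
\textbf{All flat morphisms.}
Let $k$ be algebraically closed. To every variety with isolated
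singularities one can attach a desingularization which satisfies
\textup{(i)} and commutes with \'etale morphisms, so that every flat
morphism between such varieties lifts.
\end{theorem}

\begin{proof}
See \ref{PfA}, \ref{PfB} and \ref{PfC}.
\end{proof}

\begin{parrafo}\textbf{Examples.}
Let $Q=\{y_1y_2=y_3^2\}$. Every desingularization of $Q$ dominates the
blow-up $Q'$ of the vertex. The map $(u^2,v^2,uv):\mathbb A^2\to Q$ is
smooth outside one point, but does not lift to $Q'$. So the condition
defining a family cannot be dropped on even one fiber.

Next, let $X=\{y_1y_2=u^2v^2\}$ and $f=(y_1,y_2,uv):X\to Q$. This is a
flat family. The closure of the graph of the ratios $(y_1:u)$,
$(y_1:u^2)$, $(y_1:u^2v)$ is smooth, and equals $X\times_QQ'$ over the
smooth locus of $f$. On one chart $u=ab$, $y_1=a^2b$, $y_2=bv^2$, and
the ideal of the vertex becomes $b\cdot(a,v)^2$. So agreement over the
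smooth locus does not by itself give a lifting.
\end{parrafo}

\begin{parrafo}\label{known}\textbf{The algorithms we start from.}
Let $S$ be a reduced noetherian excellent scheme over $\mathbb Q$.
\begin{description}
\item[D] There is a sequence of blow-ups of $S$, with regular centers
lying over $\Sing(S)$, whose last term is regular.
\item[P] Let $S$ be regular, let $E$ be an ordered set of regular
divisors with simple normal crossings, and let $\J$ be an ideal with
nowhere dense zero set. There is a sequence of blow-ups, with regular
centers lying over $V(\J)$, which makes $\J$ invertible. The strict
transforms of $E$ and of the exceptional divisors have simple normal
crossings, and their union is the inverse image of $E\cup V(\J)$.
\end{description}
Both sequences commute with regular morphisms, after omitting empty
centers and empty divisors. See \cite{Tem12} for \textbf{D},
\cite{Tem18} for \textbf{P}, and \cite{BM} for varieties. In the
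language of \cite{EV}, \textbf{P} is the resolution of the basic
object $(S,(\J,1),E)$.
\end{parrafo}

\section{Towers.}

\begin{parrafo}
Schemes in this section are as in \ref{known}, and ideals have nowhere
dense zero set. Recall that normalization and integral closure of
ideals commute with pull-back by regular morphisms. The
\emph{associated points} of an ideal are those of the subscheme it
defines.

An ideal on an open set $V\subset T$ has a \emph{largest extension} to
$T$, the ideal of the schematic closure. It is the only extension with
all its associated points in $V$. Taking the largest extension is
transitive, commutes with flat pull-back, and preserves integral
closedness.
\end{parrafo}

\begin{lemma}\label{rees}
Let $T$ be normal, and let $T'$ be the normalized blow-up of an ideal
$\K$. Suppose that the generic points of the divisor defined by
$\K\O_{T'}$ lie over an open set $V\subset T$. Then the integral
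closure $\overline{\K}$ is the largest extension of $\overline{\K}|_V$.
\end{lemma}

\begin{proof}
A local section of $\O_T$ lies in $\overline{\K}$ if and only if its
pull-back lies in the invertible ideal $\K\O_{T'}$. As $T'$ is normal,
this can be tested at the generic points of the divisor.
\end{proof}

\begin{definition}
A \emph{tower} $\T$ over $S$ is a sequence
\[ S\longleftarrow T_0\longleftarrow T_1\longleftarrow\cdots
   \longleftarrow T_r=T, \]
where $T_0$ is the normalization of $S$, and $T_j$ is the normalized
blow-up of a given integrally closed ideal $\K_j\subset\O_{T_{j-1}}$.
We call $T$ the \emph{top}. The \emph{marked points} are the images in
$S$ of the generic points of the divisors defined by the ideals
$\K_j\O_{T_j}$. They form a finite set $\Sigma(\T)$.
\end{definition}

Steps whose ideal is the unit ideal have no effect on the
constructions of this section and the next. Any sequence of blow-ups
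gives a tower, by normalizing its terms and taking the integral
closures of the ideals of its centers. A tower pulls back along a
regular morphism $S'\to S$ to a tower $\T_{S'}$. By flatness, the
marked points of $\T_{S'}$ are the generic points of the fibers over
$\Sigma(\T)$.

\begin{definition}\textbf{Truncation.}
Let $U\subset S$ be open. We define a tower $\T^U$ which agrees with
$\T$ over $U$. Set $T^U_0=T_0$. Given $T^U_{j-1}$, let $\K_j^U$ be the
largest extension to $T^U_{j-1}$ of the restriction of $\K_j$ over
$U$, and let $T_j^U$ be its normalized blow-up. The top is denoted by
$T^U$.
\end{definition}

\begin{lemma}\label{trunc}
\textup{(1)} The tower $\T^U$ depends only on $\T_U$, and its
formation commutes with regular pull-back.

\textup{(2)} If $\Sigma(\T)\subset U$, then $\T^U=\T$.

\textup{(3)} For fixed $\T$, the tower $\T^U$ depends only on
$U\cap\Sigma(\T)$. In particular $\T$ has finitely many truncations.
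\end{lemma}

\begin{proof}
Part (1) is clear, and (2) follows from Lemma~\ref{rees} by induction
on $j$. For (3), replace one of the two open sets by their
intersection, so that $U'\subset U$. By (2), applied over $U$, the
tower $\T^{U'}$ agrees with $\T$ over $U$. Transitivity of the largest
extension now gives $\T^{U'}=\T^U$, step by step.
\end{proof}

The sets $U\cap\Sigma(\T)$ are exactly the subsets of $\Sigma(\T)$
which are stable under generization within $\Sigma(\T)$.

\begin{proposition}\label{lift}
Let $f:X\to Y$ be a family with smooth locus $U$. Let $\T$ be a tower
over $Y$, and let $\mathbf W$ be a tower over $X$ whose restriction to
$U$ is the pull-back of $\T$. Then $W^U$ is the normalization of
$(X\times_YT)_{\rm red}$. Hence $f$ lifts to $W\to T$ whenever $W$
dominates $W^U$.
\end{proposition}

\begin{proof}
Let $N_j$ be the normalization of $(X\times_YT_j)_{\rm red}$. The open
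set $U\times_YT_j$ is dense in every fiber over $T_j$, so it is dense.
Thus $N_j$ is a modification of $X$, and each of its components
dominates a component of $T_j$. Also $N_0$ is the normalization of
$X$.

Let $N$ be the normalized blow-up of $\K_j\O_{N_{j-1}}$. It maps to
the blow-up $B$ of $\K_j$, and $N\to X\times_YB$ is finite. Since $N$
is normal, $N\to B$ factors through $T_j$. So $N\to X\times_YT_j$ is
finite and is an isomorphism over $U$. Therefore $N=N_j$.

Let $D\subset T_j$ be the divisor defined by $\K_j\O_{T_j}$. Then
$U\times_YD$ is dense in $X\times_YD$, again because it is dense in
each fiber, and it has pure dimension $\dim X-1$. A component of the
divisor defined by $\K_j\O_{N_j}$ has the same dimension and is finite
over $X\times_YD$. Its generic point therefore lies over $U$. By
Lemma~\ref{rees}, the integral closure of $\K_j\O_{N_{j-1}}$ is the
largest extension of its restriction over $U$. Induction on $j$ gives
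$N_j=W_j^U$.
\end{proof}

\begin{parrafo}\label{ideal}\textbf{The ideal of a tower.}
We define ideals $\fa_j$ on $T_0$ with normalized blow-up $T_j$. Set
$\fa_0=\O$, and set $\fa_j=\fa_{j-1}$ if $\K_j=\O$. Otherwise, let
$p:T_{j-1}\to T_0$ be the projection, and put
\[ \fb_j=p_*(\fa_{j-1}^m\K_j)\subset\O_{T_0},\qquad
   \fa_j=\fa_{j-1}\fb_j, \]
where $m\geq1$ is the least integer for which
$\fb_j\O_{T_{j-1}}=\fa_{j-1}^m\K_j$. It exists because
$\fa_{j-1}\O_{T_{j-1}}$ is $p$-ample.

Write $\fa(\T)=\fa_r$. This ideal is trivial outside the images of the
centers, and its formation commutes with \emph{surjective} regular
morphisms. A normal modification of $S$ dominates $T$ if and only if
it makes $\fa(\T)$ invertible. In particular, domination can be tested
after a surjective regular pull-back.
\end{parrafo}

\section{Settled points.}

We want towers whose top dominates all their truncations. An \'etale
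morphism can separate branches and so create new truncations. We
therefore formulate the condition on strict henselizations.

\begin{definition}
Let $\T$ be a tower over a variety $X$, let $\xi\in X$, and let
$S=\Spec\O^{sh}_{X,\xi}$. The point $\xi$ is \emph{settled} if $T_S$
dominates the top of every truncation of $\T_S$.

Let $S^\circ$ be the punctured spectrum. On the normalization of $S$,
set
\[ \fa_\xi=\prod\fa(\T_S^U),\qquad U\subset S^\circ\text{ open}, \]
with one factor for each value of $U\cap\Sigma(\T_S)$.
\end{definition}

The only open set not contained in $S^\circ$ is $S$, and $\T_S^S=\T_S$.
So $\xi$ is settled if and only if $\fa_\xi\O_{T_S}$ is invertible.
Points over which all the $\K_j$ are trivial, such as the generic
points, are settled.

\begin{lemma}\label{bc}
Let $X'\to X$ be a base change sending $\xi'$ to $\xi$. Then $\xi'$ is
settled for $\T_{X'}$ if and only if $\xi$ is settled for $\T$. If the
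two points have the same codimension, then $\fa_{\xi'}$ is the
pull-back of $\fa_\xi$.
\end{lemma}

\begin{proof}
The induced homomorphism $O\to O'$ of strict henselizations is local
and regular. Let $\mathfrak p$ be a prime of $O$. The normalization of
$O/\mathfrak p$ is finite and local, with the same residue field. Its
tensor product with $O'$ is then local and normal, hence a domain, and
it contains $O'/\mathfrak pO'$. So $\mathfrak pO'$ is prime.

Thus $\mathfrak p\mapsto\mathfrak pO'$ is an isomorphism between the
ordered sets of marked points. By Lemma~\ref{trunc}, the truncations
over $O'$ are exactly the pull-backs of those over $O$. If the
codimensions agree, the maximal ideal of $O$ generates that of $O'$,
so the factors of the two products correspond. Both claims now follow
from \ref{ideal}.
\end{proof}

\begin{parrafo}\label{split}\textbf{Split points.}
Call $\xi$ \emph{split} if each closure of a marked point which
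contains $\xi$ is geometrically unibranch at $\xi$. Equivalently, the
map $\Sigma(\T_S)\to\Sigma(\T)$ is injective. Since $S$ is the limit
of the \'etale neighborhoods of $\xi$, every point becomes split in
one of them. Split points form a constructible set, since the number
of geometric points in a fiber of a normalization is constructible.

Let $\xi$ be split, and let $U\subset S$ be open. Remove from $X$ the
closures of the images of the marked points outside $U$. The inverse
image in $S$ of the remaining open set has the same marked points as
$U$. So, at a split point, every truncation of $\T_S$ is the pull-back
of a truncation of $\T$.
\end{parrafo}

\begin{lemma}\label{constr}
The points which are not settled form a constructible set.
\end{lemma}

\begin{proof}
Let $X'\to X$ be \'etale. For each of the finitely many truncations of
$\T_{X'}$, the points of $X'$ near which $T_{X'}$ fails to dominate
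its top form a closed set. By \ref{split}, a split point of $X'$ is
unsettled if and only if it lies in one of these sets. So the split
unsettled points of $X'$ form a constructible set.

The images of the split loci of the various $X'$ are constructible and
cover $X$. Finitely many suffice, by compactness of the constructible
topology. Now apply Lemma~\ref{bc} and Chevalley's theorem.
\end{proof}

\begin{parrafo}\label{spread}\textbf{Spreading.}
Fix $c\geq1$, and write $T_\xi=T\times_X\Spec\O_{X,\xi}$. Suppose that
for each $\xi$ of codimension $c$ we have an ideal $\J_\xi$ on $T_\xi$
which is trivial outside the closed fiber, and that only finitely many
of these ideals are proper. Their \emph{spread} is the intersection of
the ideals of the schematic closures of the $V(\J_\xi)$ in $T$. It is
the only ideal with these localizations whose associated points all
lie over points of codimension $c$. It is trivial over the points of
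codimension less than $c$.

The condition on associated points is preserved by a base change
$X'\to X$. Indeed, the associated points of the pull-back lie over the
generic points of the fibers $X'_\xi$, and these have codimension $c$.
So the compatibility of a spread with base change can be checked over
the points of codimension $c$ of $X'$.
\end{parrafo}

\begin{proposition}\label{step}
Let $c\geq1$, and let $\T$ be a tower over a variety $X$ for which all
points of codimension less than $c$ are settled. There is an ideal
$\J_c(\T)\subset\O_T$ such that:
\begin{description}
\item[(a)] Its zero set lies over the closure of the unsettled points
of codimension $c$, which are finite in number.
\item[(b)] It commutes with base change.
\item[(c)] Suppose that $\T$ is enlarged by steps which are trivial
over the points of codimension less than $c$, and that $\J_c(\T)$
becomes invertible over each point of codimension $c$. Then all points
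of codimension at most $c$ are settled for the enlarged tower.
\end{description}
\end{proposition}

\begin{proof}
The unsettled set is constructible and has no point of codimension
less than $c$. Its points of codimension $c$ are therefore among the
generic points of its closure, so they are finite in number.

Let $\xi$ have codimension $c$. The strict henselization of $S$ at a
point of $S^\circ$ is a strict henselization of $X$ at a settled
point. By Lemma~\ref{trunc}(1), the ideal $\fa_\xi\O_{T_S}$ is
invertible over $S^\circ$. Let $\mathcal F$ be its first Fitting ideal
as a module. The zero set of $\mathcal F$ is the locus where
$\fa_\xi\O_{T_S}$ is not invertible, so $\mathcal F$ contains some
power $\m_\xi^N$. The automorphisms of $S$ over $X$ permute the
factors of $\fa_\xi$, and so they preserve $\mathcal F$. By Galois
descent along $\O_{X,\xi}/\m_\xi^N\to\O^{sh}_{X,\xi}/\m_\xi^N$, the
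ideal $\mathcal F$ comes from an ideal $\J_\xi$ on $T_\xi$. This ideal
is trivial if $\xi$ is settled.

Let $\J_c(\T)$ be the spread of the $\J_\xi$. Then (a) holds, and (b)
follows from Lemma~\ref{bc} and \ref{spread}.

In (c), nothing changes over the points of codimension less than $c$.
For $\xi$ of codimension $c$, the truncations along open subsets of
$S^\circ$ do not change either, by Lemma~\ref{trunc}(1). Now a module
of rank one with invertible first Fitting ideal is invertible modulo
torsion \cite[Lemma 1]{Lip}. So $\fa_\xi$ becomes invertible on the
new top, which therefore dominates all these truncations.
\end{proof}

\section{Algorithms of desingularization.}

\begin{parrafo}\label{PfA}\textbf{Proof of Theorem~\ref{ThA}.}
Apply \textbf{D} to $X$. Then apply \textbf{P}, with $E=\emptyset$, to
the ideal of the reduced inverse image of $\Sing(X)$. This gives a
sequence of blow-ups $\mathbf B_0$ which satisfies (i) and commutes
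with base change. Its last term carries an ordered set of divisors
whose union is the inverse image of $\Sing(X)$.

Suppose that $\mathbf B_{c-1}$ has these properties, and that all
points of codimension less than $c$ are settled for its tower $\T$.
Define $\mathbf B_c$ by appending the sequence \textbf{P} for the
ideal $\J_c(\T)$ and the current set of divisors. Points of $\Reg(X)$
are settled, so the new centers lie over $\Sing(X)$, and (i) is
preserved. By Proposition~\ref{step}, the sequence $\mathbf B_c$
commutes with base change, and all points of codimension at most $c$
are settled for it.

For $c>\dim X$ nothing is appended. Let $R(X)$ be the last term of the
final sequence. It satisfies (i) and (ii). Since all points are
settled, it dominates the top of every truncation of its tower.

Let $f:X\to Y$ be a family with smooth locus $U$. Both $U\to X$ and
$U\to Y$ are smooth, so the towers of $X$ and of $Y$ have the same
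pull-back to $U$. Proposition~\ref{lift} gives (iii). \qed
\end{parrafo}

\begin{parrafo}\label{prodid}\textbf{Products of towers.}
Let $\K$ and $\K'$ be integrally closed ideals on normal varieties $V$
and $V'$. On the normal variety $V\times V'$ we have
$\K\K'=\K\O\cap\K'\O$. This ideal is integrally closed, since the
projections are flat with geometrically normal fibers. Its normalized
blow-up is the product of the normalized blow-ups. Its associated
points are among the generic points of the sets $\bar\delta\times V'$
and $V\times\bar\delta'$, where $\delta$ is associated to $\K$ and
$\delta'$ to $\K'$.

Thus towers $\T$ over $Y$ and $\mathbf W$ over $Z$, of the same
length, define a tower $\T\times\mathbf W$ over $Y\times Z$. If
$U_1\subset Y$ and $U_2\subset Z$ are dense open sets, the description
of associated points gives, step by step,
\[ (\T\times\mathbf W)^{U_1\times U_2}=\T^{U_1}\times\mathbf W^{U_2}. \]
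\end{parrafo}

\begin{lemma}\label{prodset}
Let $\xi\in Y\times Z$ have projections $\eta$ and $\zeta$. If these
are settled for $\T$ and $\mathbf W$ respectively, then $\xi$ is
settled for $\T\times\mathbf W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{bc}, we may assume that $k$ is algebraically closed and
that $\xi$ is a closed point. Passing to \'etale neighborhoods, we may
also assume that $\eta$ and $\zeta$ are split, and that the
irreducible components $Y_\beta$ and $Z_\alpha$ through them are
unibranch there. A product of unibranch varieties is unibranch, so
$\xi$ is split. By \ref{split}, it is enough to consider truncations
along open sets $U\subset Y\times Z$.

A tower begins with the normalization, so it is truncated separately
over each irreducible component. Over $Y_\beta\times Z_\alpha$, the
marked points are the generic points of the sets
$\bar\sigma\times Z_\alpha$ and $Y_\beta\times\bar\tau$, where
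$\sigma$ is marked over $Y_\beta$ and $\tau$ over $Z_\alpha$. Let
$U_1\subset Y_\beta$ be the complement of those $\bar\sigma$ for which
$\bar\sigma\times Z_\alpha$ misses $U$. Define $U_2\subset Z_\alpha$
in the same way. On this component, $U_1\times U_2$ and $U$ contain
the same marked points. By Lemma~\ref{trunc}(3) and \ref{prodid}, the
top of the truncation is $T^{U_1}\times W^{U_2}$. By hypothesis, it is
dominated near $\xi$ by the corresponding component of $T\times W$.
\end{proof}

\begin{parrafo}\label{PfB}\textbf{Proof of Theorem~\ref{ThB}.}
We construct a tower $X_0\leftarrow X_1\leftarrow\cdots$ over $X$ with
exactly one step for each codimension. Write $\T_c$ for its first $c$
steps. We require that $\T_c$ commute with base change and be trivial
over $\Reg(X)$. We also require that each point of codimension at most
$c$ be settled for $\T_c$, and that $X_c$ be regular over it. The
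normalization $X_0$ has these properties for $c=0$.

Given $\T_{c-1}$, blow up $\J_c(\T_{c-1})$ and apply \textbf{D} to the
result. For $\xi$ of codimension $c$, this auxiliary sequence
localizes to a tower over $(X_{c-1})_\xi$, with regular top and with
centers lying over $\xi$. Let $\K_\xi$ be the integral closure of the
ideal \ref{ideal} of this tower. If $\xi$ is settled and $X_{c-1}$ is
regular over $\xi$, then $\K_\xi$ is trivial. This is the case for all
but finitely many $\xi$, because the image of $\Sing(X_{c-1})$ is
closed of codimension at least $c$.

Let $\K_c$ be the spread of the $\K_\xi$, and let $X_c$ be its
normalized blow-up. The requirements follow from
Proposition~\ref{step}, \ref{ideal} and \ref{spread}. Put $M(X)=X_c$
for $c\geq\dim X$. It is a desingularization which satisfies (ii), and
(iii) follows as in \ref{PfA}.

\medskip

Now let $X=Y\times Z$. We prove by induction that
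$\T_c(X)=\T_c(Y)\times\T_c(Z)$. Assuming this for $c-1$, we must show
that
\[ \K_c(X)=\K_c(Y)\,\K_c(Z)\qquad\text{on }Y_{c-1}\times Z_{c-1}. \]
By \ref{prodid}, the associated points of both sides lie over points
of codimension $c$. So we may compare them over such a point $\xi$.
Let its projections $\eta$ and $\zeta$ have codimensions $a$ and $b$.
Then $a+b\leq c$.

If $b=0$, the projection to $Y$ is smooth at $\xi$, and $\K_c(Z)$ is
trivial over $\zeta$. The equality then follows from base change. The
case $a=0$ is symmetric.

Otherwise $a,b\leq c-1$, and the right side is trivial over $\xi$.
Moreover $Y_{c-1}\times Z_{c-1}$ is smooth over $k$ at the points
above $\xi$, and $\xi$ is settled by Lemma~\ref{prodset}. So the left
side is trivial over $\xi$ as well. \qed
\end{parrafo}

Koll\'ar's observation shows that Theorems \ref{ThA} and \ref{ThB}
cannot be merged. The monodromy argument familiar from the Whitney
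umbrella shows more: in Theorem~\ref{ThB}, even normal crossings in
the \'etale local sense are impossible.

\begin{proposition}
Let $k$ be algebraically closed. Let $\rho$ assign a desingularization
to each variety, and commute with \'etale morphisms and with products.
Then, for some $X$ of dimension five, the inverse image of $\Sing(X)$
in $\rho(X)$ is not a divisor with normal crossings.
\end{proposition}

\begin{proof}
Let $Q$ be the quadric cone, and let $C\subset\rho(Q)$ be an
irreducible exceptional curve. Set
\[ X=(Q\times Q\times\mathbb A^1)/\iota,\qquad\iota(p,q,s)=(q,p,-s). \]
Over $s\neq0$ the quotient map is \'etale, so there $\rho(X)$ equals
$(\rho(Q)\times\rho(Q)\times\mathbb G_m)/\iota$.

Suppose that the inverse image of $\Sing(X)$ has normal crossings. Its
points, together with an ordered pair of distinct local branches, form
a scheme which is finite over $\rho(X)$. Exchanging the two branches
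is a free involution of this scheme. One component $V$ is birational
to $C\times C\times\mathbb A^1$, and the involution corresponds to
$\iota$.

Let $\nu$ be the order of vanishing along the curve $\{(p,p,0)\}$.
Since $\iota$ fixes this curve and acts by $-1$ on its normal space,
it fixes $\nu$ and acts trivially on its residue field. The valuation
$\nu$ has a center on $X$, hence on $V$. The involution fixes that
center pointwise, a contradiction.
\end{proof}

\section{Flat morphisms.}

\begin{parrafo}\label{tools}
From now on $k$ is algebraically closed. Let $\mathcal C$ be the class
of complete noetherian local $k$-algebras with residue field $k$ which
are reduced and equidimensional, and whose only singular point is the
closed one. We use two results on a ring $A\in\mathcal C$ of dimension
$d$.
\begin{description}
\item[F1] There is an $N$ such that every $A'\in\mathcal C$ of
dimension $d$ with $A'/\m_{A'}^N\cong A/\m_A^N$ is isomorphic to $A$
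(\cite{Hir65}, \cite{CS}).
\item[F2] Let $\ca(A)$ be the common annihilator of the modules
$\Ext^i_A(L,L')$, for $i>2d$ and $L,L'$ finitely generated. Then
$\ca(A)$ is $\m_A$-primary \cite[Theorem 5.3]{IT}.
\end{description}
Put $\ell(A)=\dim_kA/\ca(A)\geq1$. Let $A\to B$ be a finite flat
homomorphism in $\mathcal C$, of degree $e$. Since $A/\ca(A)$ is
artinian, $\ca(A)$ is the intersection of finitely many of the
annihilators above. By flatness $\ca(B)\subset\ca(A)B$. Hence
\[ \ell(B)\geq e\,\ell(A)\qquad\text{and}\qquad
   \m_B^{\ell(B)}\subset\m_AB. \]

Every derivation $\delta$ of $A$ preserves $\m_A$. Indeed,
$\exp(t\delta)$ is an automorphism of $A[[t]]$, and the singular locus
of this ring is defined by $\m_AA[[t]]$.
\end{parrafo}

\begin{lemma}\label{rigid}
\textbf{Rigidity.}
Let $A\in\mathcal C$, and let $A\to C$ be a flat local homomorphism of
noetherian local $k$-algebras. If an ideal $I\subset A$ is stable
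under $\Der_k(A)$, then $IC$ is stable under every $k$-derivation of
$C$.
\end{lemma}

\begin{proof}
Write $A=k[[y_1,\ldots,y_n]]/(g_1,\ldots,g_s)$. Derivations from $A$
to $A$, or to $C$, are continuous. So they correspond to the vectors
over that ring which lie in the kernel of the matrix
$(\partial g_i/\partial y_j)$. Kernels commute with flat extension.
Hence the restriction to $A$ of a derivation of $C$ is a $C$-linear
combination of derivations of $A$.
\end{proof}

The next proof passes from rigidity to finiteness by an orbit
argument, as is customary for rigid modules. Limits of local rings are
taken by ultraproducts, as in \cite{Sch}.

\begin{proposition}\label{finite}
Let $B\in\mathcal C$. Suppose that each $A\in\mathcal C$ with
$\ell(A)<\ell(B)$ is given an $\m_A$-primary ideal $I(A)$, which is
respected by isomorphisms and stable under $\Der_k(A)$. Then only
finitely many ideals $I(A)B$ arise from finite flat homomorphisms
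$A\to B$ in $\mathcal C$ of degree at least two.
\end{proposition}

\begin{proof}
Suppose that $\varphi_i:A_i\to B$, for $i\in\mathbb N$, give pairwise
distinct ideals. Write $\ell=\ell(B)$. By \ref{tools}, the degrees are
at most $\ell$. The embedding dimension of $A_i$ is the minimal number
of generators of $\m_{A_i}B$, and it is bounded because this ideal
contains $\m_B^\ell$. So we may assume that the degree $e$ and the
embedding dimension $n$ are constant. Write $A_i=k[[y]]/G_i$, with
$y=(y_1,\ldots,y_n)$.

\medskip\noindent\emph{Step 1: the limit is flat.}
Fix a nonprincipal ultrafilter, to which ``almost all $i$'' will
refer. Let $K$ be the ultrapower of $k$, an algebraically closed
field. A subscript $K$ denotes completed extension of scalars.

The ultraproducts of the ideals $(G_i+(y)^N)/(y)^N$ are the images of
a single ideal $G\subset K[[y]]$. Put $A_\infty=K[[y]]/G$. The
$\varphi_i$ define a homomorphism $\varphi:A_\infty\to B_K$. By
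Nakayama's lemma, $\m_{B_K}^\ell\subset\m_{A_\infty}B_K$. It follows
that $B_K/\m_{A_\infty}^NB_K$ is the ultraproduct of the rings
$B/\m_{A_i}^NB$. So it is free of rank $e$ over
$A_\infty/\m_{A_\infty}^N$ for all $N$, and $\varphi$ is finite and
flat.

The ring $B_K$ belongs to the class $\mathcal C$ over $K$. By descent,
$A_\infty$ is reduced, equidimensional, and regular outside its closed
point. Its embedding dimension is $n>\dim B$, so it also belongs to
this class.

\medskip\noindent\emph{Step 2: the limit is defined over $k$.}
Let $\partial\in\Der_k(K)$ act on $K[[y]]$ and on $B_K$ through the
coefficients. Let $g$ be a vector of generators of $G$. Applying
$\partial$ to $g(\varphi(y))=0$ shows that $\partial g$ is a
$B_K$-linear combination of the vectors $\partial g/\partial y_j$. By
faithful flatness, it is an $A_\infty$-linear combination of them. So
some derivation $\partial+\sum a_j\,\partial/\partial y_j$ preserves
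$G$. By the last remark of \ref{tools}, each $a_j$ lies in $(y)$.

Fix $N$. The connected algebraic group $\Gamma=\Aut(k[y]/(y)^N)$ acts
on the Grassmannians of $k[y]/(y)^N$. The ideal $G$ gives a $K$-point
$P$ of one of them. Let $V$ be its closure over $k$. The vectors
$\partial P$, for $\partial\in\Der_k(K)$, span the tangent space of
$V$ at $P$. We have just shown that they are tangent to the orbit of
$P$. In characteristic zero, this implies that the irreducible variety
$\overline{\Gamma V}$ has the same dimension as the orbit of a general
$k$-point of $V$. Such an orbit is open in $\overline{\Gamma V}$, so
it contains $P$. It therefore contains the points given by $G_i$ for
almost all $i$.

Take $N$ as in \textbf{F1} for $A_\infty$. We obtain an isomorphism of
$K$-algebras $\psi:A_K\to A_\infty$, where $A$ is one of the $A_i$.

\medskip\noindent\emph{Step 3: the ideal is defined over $k$.}
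Apply Lemma~\ref{rigid} to the flat homomorphism
$A\to A_K\to A_\infty\to B_K$. The ideal $I(A)B_K$ has finite colength
and is stable under $\Der_k(K)$. Write it in reduced echelon form
modulo a power of the maximal ideal. Its coefficients are then killed
by all of $\Der_k(K)$, so they lie in $k$. Thus
$I(A)B_K=\mathfrak cB_K$ for an ideal $\mathfrak c\subset B$.

\medskip\noindent\emph{Step 4: return to the sequence.}
Choose $q$ with $\m_A^q\subset I(A)$. The images of the algebraic
groups $\Aut(A/\m_A^N)$ in $\Aut(A/\m_A^q)$ stabilize as $N$ grows. The
same holds for every larger $q$, and the stable images form a
surjective inverse system. So, for large $N$, each automorphism of
$A/\m_A^N$ agrees modulo $\m_A^q$ with an automorphism of $A$. Choose
such an $N$ which also satisfies \textbf{F1} for $A$.

The reduction of $\psi$ at order $N$ is an ultraproduct of
isomorphisms $\psi_i:A/\m_A^N\to A_i/\m_{A_i}^N$, defined for almost
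all $i$. By the choice of $N$, each $\psi_i$ agrees at order $q$ with
an isomorphism $A\to A_i$. Hence $I(A_i)$ contains $\m_{A_i}^q$, and
it equals $\psi_i(I(A))$ modulo this ideal.

All the ideals $I(A_i)B$ then contain $\m_B^{\ell q}$, and their
ultraproduct modulo this power is the image of
$I(A)B_K=\mathfrak cB_K$. Therefore $I(A_i)B=\mathfrak c$ for almost
all $i$, a contradiction.
\end{proof}

\begin{parrafo}\label{PfC}\textbf{Proof of Theorem~\ref{ThC}.}
We define ideals $I(B)$ as in Proposition~\ref{finite}, by induction
on $\ell(B)$. Let $\mathfrak q$ be the product of $\m_B$ and of the
finitely many distinct ideals $I(A)B$ given by that proposition. Apply
\textbf{D} to $\Spec B$, and then \textbf{P} to the pull-back of
$\mathfrak q$, with $E=\emptyset$. All centers lie over the closed
point.

Run the procedure of \ref{ideal} on this sequence without normalizing.
Here $\K_j$ is the ideal of the $j$-th center, and $\fb_j$ consists of
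the elements of $B$ which pull back to sections of $\fa_{j-1}^m\K_j$.
A suitable $m$ still exists: for large $m$, the global sections of
$\fa_{j-1}^m\O$ on the blow-up of $\fa_{j-1}$ are the elements of
$\fa_{j-1}^m$. We get an $\m_B$-primary ideal $I(B)$ whose blow-up is
the last term of the sequence. The procedure commutes with faithfully
flat extension, and $I(B)$ is respected by isomorphisms.

Let $\delta\in\Der_k(B)$. By Lemma~\ref{rigid} and \ref{tools},
$\delta$ preserves $\mathfrak q$. So $\exp(t\delta)$ preserves
$\mathfrak qB[[t]]$. By functoriality of \textbf{D} and \textbf{P}, it
preserves the pull-back of our sequence to $B[[t]]$, and hence the
ideal $I(B)B[[t]]$. Thus $\delta$ preserves $I(B)$, which completes
the induction.

\medskip

For a variety $X$ with isolated singularities, let $\mathcal I_X$ be
the ideal which is trivial on $\Reg(X)$ and has completion
$I(\widehat\O_{X,x})$ at each singular point $x$. The centers above
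are supported on closed fibers, so they descend to centers over $X$.
Hence the blow-up of $\mathcal I_X$ is a desingularization which
satisfies (i). It commutes with \'etale morphisms, since it depends
only on the completed local rings.

Let $f:X\to Y$ be flat, with both varieties having isolated
singularities, and let $y\in\Sing(Y)$. Regularity descends along flat
local homomorphisms, so $f^{-1}(y)$ lies in $\Sing(X)$ and is finite.
For $x$ in this fiber, the homomorphism
$A=\widehat\O_{Y,y}\to B=\widehat\O_{X,x}$ is finite and flat. If its
degree is one, then $I(A)B=I(B)$. Otherwise $I(A)B$ is a factor of
$\mathfrak q$. In both cases it becomes invertible on the blow-up of
$I(B)$. So $\mathcal I_Y$ pulls back to an invertible ideal on the
blow-up of $\mathcal I_X$, and $f$ lifts. \qed
\end{parrafo}

\end{document}
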